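\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]

\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\WO}{\mathring{W}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[The sharp range of $W^2_p$ solvability]
{On the sharp range of $p$ for the existence of $W^{2}_{p}$ solutions
of fully nonlinear elliptic equations under relaxed convexity assumptions}
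\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We consider the Dirichlet problem for $H(v,Dv,D^2v,x)=0$ in a bounded
$C^2$ domain of $\bR^d$. The function $H$ has ellipticity constants
$\delta,\delta^{-1}$ and, on small balls and for large $|D^2v|$, is close
in the mean to convex functions of $D^2v$. Krylov proved unique solvability
in $W^2_p$ for $p>d$. We prove it for all $p>p_*(d,\delta)$, and we show
that for $1<p\le p_*$ even Pucci's equation may have no solution. The number
$p_*$ is given by the zeros of Krawtchouk polynomials which Chen, Trudinger,
and Wang found in the sharp Alexandrov estimate. In contrast with that
estimate, solvability does not require $p>d/2$.
\end{abstract}

\maketitle

\section{Introduction}

The $W^2_p$ theory of uniformly elliptic equations
\begin{equation}\label{eq}
H[v](x):=H(v(x),Dv(x),D^2v(x),x)=0
\end{equation}
in domains of $\bR^d$ goes back to Caffarelli \cite{Caf89}, who proved
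interior estimates for $p>d$. Escauriaza \cite{Es93} extended them to
$p>d-\varepsilon$, and Winter \cite{Wi09} treated the boundary. Equations
with VMO dependence on $x$ were solved in \cite{DKL} for $H$ convex in
$D^2v$. Our starting point is Theorem 2.1 of Krylov \cite{Kr13}. It gives
unique solvability of the Dirichlet problem in $W^2_p$, $p>d$, when $H$ is
merely close in the mean to convex functions for large $|D^2v|$. Related
results are in \cite{Kr17} and \cite{Hu19}. In \cite{Kr20} Krylov allowed
unbounded drifts and exponents $p>d_0$, with a nonexplicit $d_0\in(d/2,d)$.

In this theory the restriction on $p$ comes from the Alexandrov estimate
\begin{equation}\label{ABP}
\sup|w|\le N\|a^{ij}D_{ij}w\|_{L_p}
\end{equation}
for functions vanishing on the boundary and measurable $(a^{ij})$ with
eigenvalues in $[\delta,\delta^{-1}]$. Fabes and Stroock \cite{FS84} proved
\eqref{ABP} for some $p<d$, and its range is now known. Pucci's conjecture
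about it was proved in the plane in \cite{AIM}, and in all dimensions
by Chen, Trudinger, and Wang \cite{CTW} and by Hung and Wu \cite{HW}.
That conjecture concerns matrices with prescribed trace. For the present
class and $d\ge3$, Theorem 1.2 of \cite{CTW} and the accompanying examples
show that the critical exponent in \eqref{ABP} is the largest of $d/2$ and
the numbers $p_*(n,\delta)$, $2\le n\le d$, defined in \eqref{pstar} below.

Estimate \eqref{ABP} is false for $p\le d/2$ even for the Laplacian, so no
argument based on it can reach such $p$. For these exponents $W^2_p$
contains unbounded functions, and the solvability results for \eqref{eq}
that we know of are perturbative ones of Cordes type (see \cite{MPS}).

We show that the number $d/2$ plays no role in the solvability. The theorem
of \cite{Kr13} holds for all $p>p_*(d,\delta)$ and for no other $p>1$.
One has $p_*\to1$ as $\delta\to1$, and
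$$
p_*(d,\delta)=\Big(\frac{1-\delta}{1+\delta}\Big)^2d+O(\sqrt d)
\quad\text{as }d\to\infty .
$$
Thus in high dimensions our range is larger than that of \eqref{ABP}
whenever the ellipticity ratio $\delta^{-2}$ is at most $33$.

The idea is to give up pointwise bounds. We replace \eqref{ABP} with an
estimate of $\|w\|_{L_1}$. This turns out to be enough for a version of
Lin's estimate \cite{Lin} of $D^2w$ in $L_\gamma$, with small $\gamma>0$,
in which the right-hand side is measured in $L_q$ for any $q>p_*$
(Section \ref{sec lin}). The sharp function method of \cite{DKL} and
\cite{Kr13} then gives the a priori estimate (Sections \ref{sec simple} and
\ref{sec glob}). For the existence we use Krylov's idea of cutting the
equation off by a convex operator. The cut-off of \cite{Kr13} worsens
$\delta$, and hence $p_*$, so we use Pucci's operator with the same $\delta$
(Section \ref{sec ex}). Nonexistence is proved in Section \ref{sec non}.

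The $L_1$ estimate rests on an inequality for periodic functions,
Theorem \ref{thm J}, whose proof is an adaptation of \cite{CTW}.
The exponents, the function $Q$ of the Appendix, its treatment by Morse
inequalities, and the plan of reducing to matrices with two eigenvalues
are all due to Chen, Trudinger, and Wang. So is the use of diagonal
splittings for counterexamples, which we follow in Section \ref{sec non}.
Since their main theorems require $p>d/2$, we give full proofs of what we
need. Earlier ideas in this direction are in \cite{Sv92} and \cite{FZ03}.
Integral bounds below $d/2$ for other classes of linear operators are in
\cite{KT07} and \cite{HW}, and critical exponents for Pucci's equations are
also discussed in \cite{DK}.

\section{Main results}

Fix an integer $d\ge2$ and constants $\delta,R_0\in(0,1]$, $K_0\ge0$.
Let $\cS$ be the space of symmetric $d\times d$ matrices with the norm
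$|M|=(\tr M^2)^{1/2}$, and let $\cS_\delta$ consist of those with
eigenvalues in $[\delta,\delta^{-1}]$. Pucci's operators are
$$
P^+(M)=\max_{a\in\cS_\delta}\tr aM,\qquad
P^-(M)=\min_{a\in\cS_\delta}\tr aM=-P^+(-M).
$$
By $\bF_\delta$ we denote the set of convex Lipschitz functions $F$ on $\cS$
such that $F(0)=0$ and the gradient of $F$ is in $\cS_\delta$ wherever it
exists. As in \eqref{eq}, $F[u]=F(D^2u)$. We write $t_\pm=\max(\pm t,0)$.

Let $\Omega$ be a bounded open set with $C^2$ boundary, let $B_r(z)$ be the
open ball of radius $r$ centered at $z$, and put $B_r=B_r(0)$,
$\Omega_r(z)=\Omega\cap B_r(z)$. The subspace of $W^2_p(\Omega)$ of functions
with zero trace is $\WO^2_p(\Omega)$. For $q>0$ set
$$
\av{f}_{q,E}=\Big(\frac1{|E|}\int_E|f|^q\,dx\Big)^{1/q}.
$$

\begin{assumption}\label{as1}
The function $H(u,x)$, where $u=(u',u'')$,
$u'=(u'_0,\dots,u'_d)\in\bR^{d+1}$, $u''\in\cS$, is measurable in $x$ and
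Lipschitz in $u$. Wherever it is differentiable in $u$,
$$
(H_{u''_{ij}})\in\cS_\delta,\qquad |H_{u'_i}|\le K_0\quad(1\le i\le d),
\qquad -K_0\le H_{u'_0}\le0 .
$$
\end{assumption}

The second assumption contains a parameter $\theta\ge0$ and a nonnegative
function $\bar G\in L_1(\Omega)$.

\begin{assumption}\label{as2}
For any $z\in\Omega$ and $r\in(0,R_0]$ there is
$\bar F=\bar F_{z,r}\in\bF_\delta$ such that
\begin{equation}\label{vmo}
\av{H(0,u'',\cdot)-\bar F(u'')}_{1,\Omega_r(z)}
\le\theta|u''|+\av{\bar G}_{1,\Omega_r(z)}\qquad\forall u''\in\cS .
\end{equation}
\end{assumption}

Taking $u''=0$ and $r\downarrow0$ we see that $|H(0,x)|\le\bar G(x)$ (a.e.).

\begin{remark}\label{rem comp}
In \cite{Kr13}, besides Assumption \ref{as1}, it is supposed that
$H=F(u'',x)+G$, where $|G|\le K_0|u'|+\bar G$, $|F|\le K_0|u''|$, and for
$|u''|=1$ the mean of $\sup_{t>t_0}t^{-1}|F(tu'',x)-\bar F(tu'')|$ over
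$\Omega_r(z)$ is at most $\theta$. Considering separately $|u''|>t_0$ and
$|u''|\le t_0$, one gets \eqref{vmo} with the same $\theta$ and with
$\bar G+(K_0+\delta^{-1}\sqrt d)t_0$ in place of $\bar G$. Hence
Theorem \ref{main} below contains Theorem 2.1 of \cite{Kr13}.
\end{remark}

To define the critical exponent, for $y>0$ and $j=0,\dots,d$ introduce the
Krawtchouk polynomials in $q$
\begin{equation}\label{kraw}
\Pi_j(q,y)=\sum_{i=0}^j(-1)^i\binom ji\binom qi\binom di^{-1}(1+y)^i .
\end{equation}
They are orthogonal with respect to a binomial distribution on
$\{0,\dots,d\}$ and satisfy $\Pi_0=1$ and
\begin{equation}\label{rec}
(d-j)(\Pi_j-\Pi_{j+1})+jy(\Pi_j-\Pi_{j-1})=(1+y)q\,\Pi_j,\qquad 0\le j<d
\end{equation}
(see \cite[Section 9.11]{KLS}). For $1\le m<d$ the zeros of $\Pi_m$ are
therefore simple, lie in $(0,d)$, and interlace with those of $\Pi_{m-1}$.
Let $\kappa_m(y)$ be the smallest of them. It is continuous in $y$ and
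strictly decreasing in $m$. Interlacing and the equality $\Pi_j(0,y)=1$ give
\begin{equation}\label{sturm}
\Pi_j(q,y)>0\ \text{ for all }j\le m\quad\Longleftrightarrow\quad
q<\kappa_m(y).
\end{equation}
Set
\begin{equation}\label{pstar}
y_m=\delta^2\,\frac{d-m}m,\qquad
p_*=p_*(d,\delta)=\max_{1\le m<d}\kappa_m(y_m).
\end{equation}
Since $\kappa_1(y_1)=d/(1+(d-1)\delta^2)$, we have $1\le p_*<d$.

\begin{theorem}\label{main}
Let $p\in(p_*,\infty)$. There is $\theta>0$, depending only on $d$,
$\delta$, $p$, and $\Omega$, with the following property. If Assumptions
\ref{as1} and \ref{as2} hold with this $\theta$ and with
$\bar G\in L_p(\Omega)$, then

(i) for any $g\in W^2_p(\Omega)$ there is exactly one
$v\in g+\WO^2_p(\Omega)$ such that $H[v]=0$ in $\Omega$ (a.e.);

(ii) with $N$ depending only on $d,\delta,p,K_0,R_0$, and $\Omega$,
\begin{equation}\label{est}
\|v\|_{W^2_p(\Omega)}\le N\|\bar G\|_{L_p(\Omega)}+N\|g\|_{W^2_p(\Omega)} .
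\end{equation}
\end{theorem}

\begin{theorem}\label{sharp}
Let $p_*>1$. For every $\Omega$ there is a nonnegative
$f\in L_{p_*}(\Omega)$ such that the equation $P^+[v]+f=0$ has no solution
in $\WO^2_p(\Omega)$ for any $p>1$.
\end{theorem}

The function $H=P^+(u'')+f(x)$ satisfies our assumptions, and those of
\cite{Kr13}, with every $\theta$ and with $\bar G=f$. Thus Theorem \ref{main}
is false for each $p\in(1,p_*]$.

\begin{remark}
The range is sharp for the class of all $H$ with a given $\delta$.
A particular equation may be solvable in a larger range, as linear ones
with VMO coefficients are.
\end{remark}

\begin{example}
We have $p_*(2,\delta)=2/(1+\delta^2)$. For $d=3$ and
$q=\kappa_1(y_1)=3/(1+2\delta^2)$ a computation gives
$$
(1+2\delta^2)^2\,\Pi_2(q,y_2)=(1-\delta^2)(\delta^4/4-\delta^2)\le0 .
$$
Hence $p_*(3,\delta)=3/(1+2\delta^2)$, which is below $d/2$ if
$\delta^2>1/2$. In any dimension, for $\delta=1$ we have
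$\Pi_j(1,y_m)=1-j/m$, so that $p_*(d,1)=1$, and $p_*\to1$ as $\delta\to1$.
Finally, Lemma \ref{lem asym} shows that $p_*<d/2$ for all large $d$ if
$\delta>3-2\sqrt2$.
\end{example}

Let $\bL_{\delta,K}$ be the set of operators $L=a^{ij}D_{ij}+b^iD_i-c$ with
measurable coefficients such that $(a^{ij})\in\cS_\delta$, $|b^i|\le K$,
$0\le c\le K$. We often use the standard fact that, under Assumption
\ref{as1}, $H[u]-H[v]=L(u-v)$ for some $L\in\bL_{\delta,K_0}$ depending on
$u$ and $v$. If $H$ is independent of $u'$, one can take $L\in\bL_{\delta,0}$.
Constants $N$ in a proof depend only on the data listed in the statement
being proved.

\section{Estimates for linear operators with measurable coefficients}
\label{sec lin}

In this and the next section $q\in(p_*,\infty)$ is fixed. Let
$\bT^d=\bR^d/\mathbb Z^d$. The following theorem is proved in the Appendix.

\begin{theorem}\label{thm J}
There is $N=N(d,\delta,q)$ such that for any $\phi\in C^2(\bT^d)$
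$$
1\le N\int_{\bT^d}\big(P^-(I+D^2\phi)\big)_+^q\,dx .
$$
\end{theorem}

We use it to construct barriers which are small in $L_1$.

\begin{lemma}\label{lem bar}
For any nonnegative $f\in C(\bar B_R)$ there is $\psi\in C^2(\bar B_R)$
such that
$$
\psi\ge0,\qquad P^+[\psi]\le-f,\qquad
\|\psi\|_{L_1(B_R)}\le N(d,\delta,q,R)\|f\|_{L_q(B_R)} .
$$
\end{lemma}

Proof. We may assume that $f\not\equiv0$ and, by scaling, that $R=1/4$.
Take a positive $h\in C^\infty(\bT^d)$ such that $h\ge f$ in $B_R$ and
$\|h\|_{L_q(\bT^d)}\le2\|f\|_{L_q(B_R)}$. For every $c\in\bR$ there is a
constant $e(c)$ for which the cell problem
$$
P^-(cI+D^2\phi)=h+e(c)
$$
has a periodic viscosity solution \cite{Ev92}. The solution is of class
$C^2$, because $P^-$ is concave \cite[Chapters 6 and 8]{CC95}. Comparing two
solutions at the extremum points of their difference, we get
$d\delta\le(e(c')-e(c))/(c'-c)\le d\delta^{-1}$ for $c'\ne c$. Hence we can
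choose $c$ with $e(c)=0$.

At a maximum point of $\phi$ we have $P^-(cI)\ge h>0$, so that $c>0$.
Theorem \ref{thm J} applied to $\phi/c$ gives $c\le N\|h\|_{L_q(\bT^d)}$.
Normalize $\phi$ to have zero mean. Since $I\in\cS_\delta$, we have
$-\Delta\phi\le cd$. The Green function of $-\Delta$ on $\bT^d$ is integrable
and can be taken nonnegative, so $\phi\le Nc$. Now
$\psi=N_1c-\phi-c|x|^2/2$ with a suitable $N_1=N_1(d)$ has all the required
properties. The lemma is proved.

\begin{corollary}\label{cor L1}
Let $D\subset B_R$ be open, $L\in\bL_{\delta,0}$, and let
$w\in W^2_{d,loc}(D)\cap C(\bar D)$ be such that $w=0$ on $\partial D$ and
$Lw\in L_d(D)$. Then
$$
\|w\|_{L_1(D)}\le N(d,\delta,q,R)\|Lw\|_{L_q(D)} .
$$
\end{corollary}

Indeed, by H\"older's inequality we may assume that $q\le d$. Take a
continuous $f\ge0$ within distance $\varepsilon$ of $|Lw|I_D$ in $L_d(B_R)$
and the corresponding $\psi$. Then $L(\pm w-\psi)\ge f-|Lw|$ in $D$. The
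classical Alexandrov estimate gives $|w|\le\psi+N\varepsilon$. It remains to
integrate and let $\varepsilon\downarrow0$.

We need two known facts about continuous viscosity solutions of
$P^+[U]\ge0$. The first is the local maximum principle
\cite[Theorem 4.8]{CC95}: if $U$ is such a function in $B_{2r}$, then
\begin{equation}\label{lmp}
\sup_{B_r}U\le N(d,\delta)\av{U}_{1,B_{2r}} .
\end{equation}
The second is the one-sided form of Lin's estimate
\cite[Lemma 7.8]{CC95}, \cite[Proposition 3.1]{ASS}. Let $U$ be such a
function in $B_2$, and let $A_t$ be the set of points of $B_1$ at which $U$
cannot be locally touched from above by a polynomial with Hessian $tI$. Then,
with $\varepsilon_0=\varepsilon_0(d,\delta)\in(0,1]$,
\begin{equation}\label{lin}
|A_t|\le N(d,\delta)\big(t^{-1}\sup_{B_2}|U|\big)^{\varepsilon_0},\qquad t>0 .
\end{equation}
For the rest of the article $\gamma=\varepsilon_0/(d+3)$.

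\begin{lemma}\label{lem gamma}
Let $D$ be a bounded open set with Lipschitz boundary,
$L\in\bL_{\delta,0}$, and $w\in W^2_{q,loc}(D)$. Then, with
$N=N(d,\delta,q,D)$,
\begin{equation}\label{gam}
\av{D^2w}_{\gamma,D}\le N\big(\|w\|_{L_1(D)}+\|Lw\|_{L_q(D)}\big).
\end{equation}
\end{lemma}

Proof. First let $U\in C^2(\bar B_4)$ satisfy $P^+[U]\ge0$ and
$\|U\|_{L_1(B_4)}=1$. For $t\ge1$ the function $U_t=\max(U,-\sqrt t)$ is a
viscosity subsolution, and $|U_t|\le N\sqrt t$ in $B_2$ by \eqref{lmp}.
Suppose that $U(x)>-\sqrt t$ and that $U_t$ can be touched at $x$ from above
by a polynomial with Hessian $tI$. Then $D^2U(x)\le tI$, which together with
$P^+[U]\ge0$ gives $|D^2U(x)|\le N_1t$. By Chebyshev's inequality and
\eqref{lin},
$$
|B_1\cap\{|D^2U|>N_1t\}|\le t^{-1/2}+Nt^{-\varepsilon_0/2}.
$$
Since $\gamma<\varepsilon_0/2$, we conclude, dropping the normalization, that
\begin{equation}\label{sub}
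\av{D^2U}_{\gamma,B_1}\le N\|U\|_{L_1(B_4)} .
\end{equation}

Next let $w\in C^2(\bar B_4)$. Take $\psi$ from Lemma \ref{lem bar} with
$f=(P^+[w])_-$. By the subadditivity of $P^+$, both $U=w-\psi$ and $U=-\psi$
satisfy $P^+[U]\ge0$. Applying \eqref{sub} to each of them, we get
$$
\av{D^2w}_{\gamma,B_1}\le N\|w\|_{L_1(B_4)}+N\|(P^+[w])_-\|_{L_q(B_4)} .
$$
This extends by continuity to $w\in W^2_q(B_4)$. Also
$(P^+[w])_-\le|Lw|$.

Finally, let $A$ be the sum of the two norms on the right in \eqref{gam}, and
put $r(x)=\dist(x,\partial D)/5$. Scaling gives
$$
\av{D^2w}_{\gamma,B_{r(x)}(x)}\le Nr(x)^{-d-2}A,\qquad x\in D.
$$
Cover $D$ by such balls with bounded overlap. We obtain
$$
\int_D|D^2w|^\gamma\,dx\le NA^\gamma\int_Dr(x)^{-\gamma(d+2)}\,dx,
$$
and the last integral is finite because $\gamma(d+2)<1$. The lemma is proved.

\section{Interior and boundary a priori estimates in the simplest case}
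\label{sec simple}

In this section $F\in\bF_\delta$. Put $B_r^+=B_r\cap\{x_1>0\}$ and
$$
\omega(h,E)=\Big(\frac1{|E|^2}\int_E\int_E|h(x)-h(y)|^\gamma\,dxdy
\Big)^{1/\gamma}.
$$

\begin{lemma}\label{lem flat}
Let either $D_r=B_r$ for all $r$, or $D_r=B^+_r$ for all $r$. Let
$u\in W^2_q(D_R)$, and in the second case let $u$ vanish for $x_1=0$. Then
for $\tau\in(0,1/4]$
$$
\omega(D^2u,D_{\tau R})\le N\tau^{-d/\gamma}\av{F[u]}_{q,D_R}
+N\tau^\alpha\av{D^2u}_{1,D_R},
$$
where $\alpha=\alpha(d,\delta)\in(0,1)$ and $N=N(d,\delta,q)$.
\end{lemma}

Proof. By scaling we may take $R=1$. In the second case the odd extension of
$u$ belongs to $W^2_q(B_1)$. Thus by approximation we may assume that
$u\in C^\infty(\bar B_1)$, with $u$ odd in $x_1$ in the second case. Subtract
the affine function which makes the means of $u$ and $Du$ over $B_1$ vanish.
In the second case it is a multiple of $x_1$. Then by Poincar\'e's inequality
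$\|u\|_{L_1(D_1)}\le N\|D^2u\|_{L_1(D_1)}$.

By the Evans--Krylov theory and its boundary version (see \cite{CC95},
\cite{Sa88}, \cite{SS14}), there is $v\in C(\bar D_1)\cap C^2(D_1)$ such
that $F[v]=0$ in $D_1$, $v=u$ on $\partial D_1$, and
$$
|D^2v(x)-D^2v(y)|\le N|x-y|^\alpha\sup_{D_{1/2}}|v|,\qquad x,y\in D_{1/4}.
$$
Apply \eqref{lmp} to $v_+$ and $v_-$, extended by zero to $B_1$ in the second
case. We find that the last supremum is at most $N\|v\|_{L_1(D_1)}$.

The function $w=u-v$ vanishes on $\partial D_1$ and satisfies $Lw=F[u]$ for
some $L\in\bL_{\delta,0}$. By Corollary \ref{cor L1} and Lemma
\ref{lem gamma},
$$
\|w\|_{L_1(D_1)}+\av{D^2w}_{\gamma,D_1}\le N\av{F[u]}_{q,D_1}.
$$
Consequently,
\begin{align*}
\omega(D^2w,D_\tau)&\le N\tau^{-d/\gamma}\av{F[u]}_{q,D_1},\\
\omega(D^2v,D_\tau)&\le N\tau^\alpha\|u-w\|_{L_1(D_1)}
\le N\tau^\alpha\big(\av{D^2u}_{1,D_1}+\av{F[u]}_{q,D_1}\big).
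\end{align*}
Combining these estimates proves the lemma.

\begin{lemma}\label{lem curved}
For any $\mu>0$ there are $\nu\ge1$, $r_0>0$, and $N_\mu$, depending only on
$\mu,d,\delta,q$, and $\Omega$, with the following property. For any
$z\in\Omega$ and $r\in(0,r_0]$ there is $\rho\in[r,\nu r]$ such that for all
$F\in\bF_\delta$ and $u\in\WO^2_q(\Omega)$
$$
\omega(D^2u,\Omega_r(z))\le
N_\mu\av{\,|F[u]|+|Du|\,}_{q,\Omega_\rho(z)}+\mu\av{D^2u}_{q,\Omega_\rho(z)} .
$$
\end{lemma}

Proof. Here the constants $N$ do not depend on $\mu$. Fix $\nu_1\ge4$ such
that $N\nu_1^{-\alpha}\le\mu$ for the constant $N$ of Lemma \ref{lem flat}.
If $B_{\nu_1r}(z)\subset\Omega$, that lemma gives the result with
$\rho=\nu_1r$.

Otherwise there is a point of $\partial\Omega$ within distance $\nu_1r$ of
$z$. The class $\bF_\delta$ is invariant under rotations. Hence we may assume
that this point is the origin and that near it $\Omega$ is given by
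$x_1>\varphi(x')$, where $\varphi(0)=0$, $D\varphi(0)=0$, $|D^2\varphi|\le N$.
The mapping $y(x)=(x_1-\varphi(x'),x')$ preserves volume.

Take $\tau\in(0,1/4]$ and put $R=4\nu_1r/\tau$, $\rho=3R$. Suppose that $R$
is less than a small constant determined by $\Omega$. Then $y$ maps
$\Omega_r(z)$ into $B^+_{\tau R}$, and its inverse maps $B_R^+$ into
$\Omega_\rho(z)$. Also $|B^+_{\tau R}|\le N\nu_1^d|\Omega_r(z)|$. The function
$\hat u(y(x))=u(x)$ vanishes for $y_1=0$, and in $B_R^+$
$$
|D^2\hat u(y)-D^2u(x)|\le e(y):=NR|D^2u(x)|+N|Du(x)| .
$$
It follows that
$$
\omega(D^2u,\Omega_r(z))\le N\nu_1^{2d/\gamma}
\big(\omega(D^2\hat u,B^+_{\tau R})+\tau^{-d/\gamma}\av{e}_{q,B_R^+}\big).
$$
By Lemma \ref{lem flat} and the Lipschitz continuity of $F$, the right-hand
side is at most
$$
N\nu_1^{2d/\gamma}\Big(\tau^{-d/\gamma}\av{\,|F[u]|+|Du|\,}_{q,\Omega_\rho(z)}
+(\tau^\alpha+\tau^{-d/\gamma}R)\av{D^2u}_{q,\Omega_\rho(z)}\Big).
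$$
We choose first $\tau$ and then $r_0$ so small that the coefficient of the
last average does not exceed $\mu$, and we set $\nu=12\nu_1/\tau$. The lemma
is proved.

\section{Global a priori estimates}\label{sec glob}

In this section Assumption \ref{as1} is in force. We first show that
\eqref{vmo}, which concerns constant matrices, can be used for variable ones.

\begin{lemma}\label{lem freeze}
Let $1<q<s$ and $\mu>0$. There are $\theta>0$ and $N$, depending only on
$d,\delta,q,s$, and $\mu$, such that the following is true if Assumption
\ref{as2} holds with this $\theta$. Let $z\in\Omega$, $\rho\le R_0$,
$E=\Omega_\rho(z)$, and
$$
e(u'',x)=H(0,u'',x)-H(0,x)-\bar F_{z,\rho}(u'').
$$
Then for any $\cS$-valued $M\in L_s(E)$
$$
\av{e(M(\cdot),\cdot)}_{q,E}\le\mu\av{M}_{s,E}+N\av{\bar G}_{1,E}.
$$
\end{lemma}

Proof. Put $A=\av{M}_{s,E}$ and $b=\av{\bar G}_{1,E}$. We may assume that
$A>0$. The function $e$ vanishes for $u''=0$ and is Lipschitz in $u''$ with
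a constant $N(d,\delta)$. By \eqref{vmo}, used at $u''$ and at $0$, we have
$\av{e(u'',\cdot)}_{1,E}\le\theta|u''|+2b$.

Take $\eta\in(0,1)$ and an $\eta A$-net $M_1,\dots,M_n$ in the ball
$\{|u''|\le A/\eta\}$, with $n=n(d,\eta)$. Considering separately the points
at which $|M(x)|>A/\eta$ and the remaining ones, we get
$$
|e(M(x),x)|^q\le N_1\Big((A/\eta)^{q-s}|M(x)|^s+(\eta A)^q
+(A/\eta)^{q-1}\sum_{i=1}^n|e(M_i,x)|\Big),
$$
where $N_1=N_1(d,\delta,q)$. The mean of the right-hand side is at most
$$
N_1(\eta^{s-q}+\eta^q+n\eta^{-q}\theta)A^q+2N_1n\eta^{1-q}A^{q-1}b .
$$
Choose $\eta$ and then $\theta$ so that the coefficient of $A^q$ is less than
$\mu^q/2$, and apply Young's inequality to the last term. The lemma is proved.

For $z\in\Omega$ set
$$
h^\#(z)=\sup_{r>0}\omega(h,\Omega_r(z)),\qquad
\bM_qh(z)=\sup_{r>0}\av{h}_{q,\Omega_r(z)} .
$$
By the Hardy--Littlewood theorem, $\bM_q$ is bounded in $L_p(\Omega)$ if
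$q<p$. Theorem 7.1 of \cite{Kr13} states that for $p\in(1,\infty)$ and
$h\in L_p(\Omega)$
\begin{equation}\label{FS}
\|h\|_{L_p(\Omega)}\le N(d,\gamma,p,\Omega)
\big(\|h^\#\|_{L_p(\Omega)}+\av{h}_{\gamma,\Omega}\big).
\end{equation}

\begin{theorem}\label{thm apr}
Let $p\in(p_*,\infty)$. There is $\theta=\theta(d,\delta,p,\Omega)>0$ such
that, if Assumption \ref{as2} holds with this $\theta$, then for any
$u\in\WO^2_p(\Omega)$
$$
\|u\|_{W^2_p(\Omega)}\le N\big(\|H[u]\|_{L_p(\Omega)}
+\|\bar G\|_{L_p(\Omega)}+\|u\|_{L_1(\Omega)}\big),
$$
where $N$ depends only on $d,\delta,p,K_0,R_0$, and $\Omega$.
\end{theorem}

Proof. Fix $q,s$ with $p_*<q<s<p$, and put $h=|H[u]|+\bar G+|u|+|Du|$.
The function $H(0,D^2u,x)-H(0,x)$ is bounded in absolute value by $Nh$, and
it equals $Lu$ for some $L\in\bL_{\delta,0}$. By Lemma \ref{lem gamma},
\begin{equation}\label{low}
\av{D^2u}_{\gamma,\Omega}\le N\|h\|_{L_p(\Omega)} .
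\end{equation}

Let $\mu>0$ and take $\nu,r_0,N_\mu$ from Lemma \ref{lem curved}. Take
$\theta$ from Lemma \ref{lem freeze} with $\mu/N_\mu$ in place of $\mu$.
Let $z\in\Omega$ and $r\le r_1:=\min(r_0,R_0/\nu)$. We apply Lemma
\ref{lem curved} with $F=\bar F_{z,\rho}$. Since
$|F[u]|\le|e(D^2u,x)|+Nh$, Lemma \ref{lem freeze} yields
$$
\omega(D^2u,\Omega_r(z))\le2\mu\,\bM_s(D^2u)(z)+N\bM_qh(z),
$$
where $N$ may depend on $\mu$. For $r>r_1$ the left-hand side is at most
$N\av{D^2u}_{\gamma,\Omega}$. Therefore
$$
(D^2u)^\#\le2\mu\,\bM_s(D^2u)+N\bM_qh+N\|h\|_{L_p(\Omega)} .
$$
Now \eqref{FS}, \eqref{low}, and the Hardy--Littlewood theorem give
$$
\|D^2u\|_{L_p(\Omega)}\le N_0\mu\|D^2u\|_{L_p(\Omega)}+N\|h\|_{L_p(\Omega)},
$$
where $N_0$ depends only on $d,\delta,p$, and $\Omega$. We take
$\mu=1/(2N_0)$ and use the interpolation inequality
$\|u\|_{W^1_p}\le\varepsilon\|D^2u\|_{L_p}+N(\varepsilon)\|u\|_{L_1}$.
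The theorem is proved.

\section{Proof of Theorem \ref{main}}\label{sec ex}

From Theorem 2.1 of \cite{Kr13} we only need the case in which the main part
of the operator is $P^+$.

\begin{theorem}[Krylov]\label{thm Kr}
Let $s\in(d,\infty)$. Suppose that $H$ satisfies Assumption \ref{as1} and
$|H(u,x)-P^+(u'')|\le K|u'|+f(x)$ with a constant $K$ and
$f\in L_s(\Omega)$. Then the equation $H[v]=0$ has a solution in
$\WO^2_s(\Omega)$.
\end{theorem}

The next lemma takes the place of the Alexandrov estimate for operators with
lower order terms.

\begin{lemma}\label{lem drift}
Let $p\in(p_*,\infty)$, $L\in\bL_{\delta,K_0}$, and $w\in\WO^2_p(\Omega)$.
Then
$$
\|w\|_{L_1(\Omega)}\le N(d,\delta,p,K_0,\Omega)\|Lw\|_{L_p(\Omega)} .
$$
\end{lemma}

Proof. We may assume that $p\le d$ and, by density, that
$w\in\WO^2_{d+1}(\Omega)$. Put $f_0=|Lw|$. Using Theorem \ref{thm Kr}, define
$\psi_i\in\WO^2_{d+1}(\Omega)$ and $f_{i+1}$ successively by
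$$
P^+[\psi_i]=-f_i,\qquad f_{i+1}=\sqrt d\,K_0|D\psi_i|,\qquad i=0,\dots,d-1 .
$$
By the maximum principle $\psi_i\ge0$, and hence $L\psi_i\le f_{i+1}-f_i$.

Define $s_i\in[p,d]$ by $1/s_i=\max(1/p-i/d,1/d)$, so that $s_0=p$ and
$s_d=d$. Sobolev's inequality, Theorem \ref{thm apr} with $H=P^+$, and
Corollary \ref{cor L1} give
$$
\|f_{i+1}\|_{L_{s_{i+1}}(\Omega)}\le N\|\psi_i\|_{W^2_{s_i}(\Omega)}
\le N\|f_i\|_{L_{s_i}(\Omega)} .
$$
Thus $\psi=\psi_0+\dots+\psi_{d-1}$ satisfies
$$
\|\psi\|_{L_1(\Omega)}+\|f_d\|_{L_d(\Omega)}\le N\|Lw\|_{L_p(\Omega)},
\qquad L(\pm w-\psi)\ge-f_d .
$$
The classical Alexandrov estimate yields $|w|\le\psi+N\|f_d\|_{L_d(\Omega)}$.
The lemma is proved.

The difference $w$ of two solutions in Theorem \ref{main} satisfies $Lw=0$
for some $L\in\bL_{\delta,K_0}$. Hence Lemma \ref{lem drift} gives uniqueness.

To prove the existence and \eqref{est}, take $\theta$ from Theorem
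\ref{thm apr}. The function $H(u+(g,Dg,D^2g)(x),x)$ satisfies our assumptions
with the same $\theta$ and $\bar F$, and with $\bar G+N(|g|+|Dg|+|D^2g|)$ in
place of $\bar G$. Therefore we may assume that $g=0$.

For $n=1,2,\dots$ put $h_n(x)=H(0,x)I_{|H(0,x)|>n}$ and
$$
H_n(u,x)=\max\big(H(u,x)-h_n(x),\,P^+(u'')-n\big).
$$
This function satisfies Assumption \ref{as1} with the same $\delta$ and $K_0$.
Since $H(u,x)-H(0,x)\le P^+(u'')+N|u'|$, we have
$$
-n\le H_n(u,x)-P^+(u'')\le n+N|u'| .
$$
By Theorem \ref{thm Kr} with $s=\max(p,d+1)$, there is
$v_n\in\WO^2_p(\Omega)$ such that $H_n[v_n]=0$.

If $\bar F\in\bF_\delta$, then $\bar F_n=\max(\bar F,P^+-n)\in\bF_\delta$, and
$$
|H_n(0,u'',x)-\bar F_n(u'')|\le|H(0,u'',x)-\bar F(u'')|+\bar G(x).
$$
Hence $H_n$ satisfies Assumption \ref{as2} with the same $\theta$ and with
$2\bar G$. Also $Lv_n=-H_n(0,x)$ for some $L\in\bL_{\delta,K_0}$. By Theorem
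\ref{thm apr} and Lemma \ref{lem drift},
$$
\|v_n\|_{W^2_p(\Omega)}\le N\|\bar G\|_{L_p(\Omega)}
$$
with $N$ independent of $n$. Passing to a subsequence, we may assume that
$v_n\to v$ weakly in $W^2_p(\Omega)$ and strongly in $W^1_p(\Omega)$. The limit
belongs to $\WO^2_p(\Omega)$ and satisfies \eqref{est}.

It remains to show that $H[v]=0$. Put $\Phi_n=|v_n|+|Dv_n|+|D^2v_n|+\bar G$.
We have $|H[v_n]|\le N\Phi_n$. Furthermore, $H[v_n]=0$ unless $h_n\ne0$ or
$P^+[v_n]=n$, and in both these cases $N\Phi_n\ge n$. Thus for $q\in(p_*,p)$
$$
\int_\Omega|H[v_n]|^q\,dx\le Nn^{q-p}\int_\Omega\Phi_n^p\,dx\to0 .
$$
Write $H[v_n]-H[v_l]=L(v_n-v_l)$ and let $L_0\in\bL_{\delta,0}$ be the
principal part of $L$. By the above, $\|L_0(v_n-v_l)\|_{L_q(\Omega)}\to0$ as
$n,l\to\infty$. Lemma \ref{lem gamma} now shows that $D^2v_n$ is a Cauchy
sequence in measure. It is bounded in $L_p(\Omega)$, so it converges in
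$L_1(\Omega)$, necessarily to $D^2v$. Hence $H[v_n]\to H[v]$ in $L_1(\Omega)$
and $H[v]=0$. The theorem is proved.

\section{Proof of Theorem \ref{sharp}}\label{sec non}

For $y>0$ let $M_j=M_j(y)$ be the diagonal matrix whose first $d-j$ diagonal
entries equal $1$ and whose last $j$ equal $-y$. For $M\in\cS$ put
$$
V(M)=\inf_{\phi\in C^\infty(\bT^d)}
\int_{\bT^d}\big(P^-(M+D^2\phi)\big)_+^{p_*}\,dx .
$$
Mollification shows that one may equally use $\phi\in C^{1,1}(\bT^d)$.

\begin{lemma}\label{lem V}
If $p_*>1$, then $V(I)=0$.
\end{lemma}

Proof. The function $V$ is nonnegative, positively homogeneous of degree
$p_*$, and invariant under permutations of the coordinates. It is also convex
in each diagonal entry. Indeed, let $M=tM'+(1-t)M''$, where $t\in(0,1)$ and
$M',M''$ differ only in the $i$th diagonal entry. There is a periodic
$\phi_0(x_i)\in C^{1,1}$ such that $M+D^2\phi_0$ equals $M'$ for
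$x_i\in(0,t)$ and $M''$ for $x_i\in(t,1)$. Take
$\phi_1,\phi_2\in C^\infty(\bT^d)$ and smooth cut-off functions
$\zeta_1,\zeta_2$ with values in $[0,1]$, supported in these two intervals.
Test $V(M)$ with
$$
\phi_0(x_i)+n^{-2}\zeta_1(x_i)\phi_1(nx)+n^{-2}\zeta_2(x_i)\phi_2(nx).
$$
Let $n\to\infty$, then let $\zeta_1,\zeta_2$ tend to the indicators of the
intervals, and minimize over $\phi_1,\phi_2$. This gives
$V(M)\le tV(M')+(1-t)V(M'')$.

Put $v_j=V(M_j(y))$. For small $s>0$ every diagonal entry of $(1-s)M_j$ is a
convex combination of $1$ and $-y$. In $1-s$ the weight of $-y$ is $s/(1+y)$,
and in $-(1-s)y$ the weight of $1$ is $sy/(1+y)$. Using the convexity in one
entry after another, we get
$$
(1-s)^{p_*}v_j\le v_j+\frac s{1+y}
\big((d-j)(v_{j+1}-v_j)+jy(v_{j-1}-v_j)\big)+O(s^2).
$$
Letting $s\downarrow0$ yields
\begin{equation}\label{vrec}
(d-j)(v_j-v_{j+1})+jy(v_j-v_{j-1})\le(1+y)p_*v_j,\qquad0\le j<d .
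\end{equation}

Choose $m$ with $p_*=\kappa_m(y_m)$ and write $\Pi_j=\Pi_j(p_*,y)$. At $y=y_m$
we have $\Pi_m=0$ and $\Pi_j>0$ for $j<m$. Formula \eqref{kraw} shows that
$(1+y)\partial_y\Pi_m=m(\Pi_m-\Pi_{m-1})$, which is negative at $y_m$. Hence
there is $c>0$ such that, for $y<y_m$ close to $y_m$, all of
$\Pi_0,\dots,\Pi_m$ are positive and $\Pi_m\ge c(y_m-y)$.

For such $y$ put $W_j=v_{j+1}\Pi_j-v_j\Pi_{j+1}$. Multiply \eqref{vrec} by
$\Pi_j$ and subtract \eqref{rec} multiplied by $v_j$. We find $W_0\ge0$ and
$(d-j)W_j\ge jyW_{j-1}$ for $1\le j<m$. Thus $v_j/\Pi_j$ is nondecreasing for
$j\le m$, and
$$
c(y_m-y)V(I)\le v_0\Pi_m\le v_m\le\big(P^-(M_m(y))\big)_+^{p_*}
=\big(\delta^{-1}m(y_m-y)\big)^{p_*}.
$$
We divide by $y_m-y$ and let $y\uparrow y_m$. The lemma is proved.

To prove the theorem, assume without loss of generality that
$\bar B_R\subset\Omega$. By Lemma \ref{lem V} there are nonnegative
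$\phi_n\in C^\infty(\bT^d)$ such that the $L_{p_*}(\bT^d)$ norm of
$(P^-(I+D^2\phi_n))_+$ is at most $4^{-n}$. Put
$$
U_n(x)=\tfrac12(R^2-|x|^2)-\varepsilon_n^2\phi_n(x/\varepsilon_n),\qquad
f_n=(P^+[U_n])_- ,
$$
where $\varepsilon_n\in(0,1)$ is so small that $U_n\ge R^2/4$ in $B_{R/2}$.
Then $U_n\le0$ on $\partial B_R$, the function $f_n$ is continuous, and
$\|f_n\|_{L_{p_*}(\Omega)}\le N4^{-n}$ with $N$ independent of $n$. Hence
$f=\sum_n2^nf_n\in L_{p_*}(\Omega)$.

Suppose that $v\in\WO^2_p(\Omega)$, $p>1$, satisfies $P^+[v]=-f$. Then
$\Delta v\le0$, so $v\ge0$. Fix $n$. Since $P^+$ is convex, the mollifications
$v^{(\eta)}$ satisfy
$$
P^+[v^{(\eta)}]\le-2^nf_n^{(\eta)}\le P^+[2^nU_n]+o(1)
$$
uniformly in $\bar B_R$ as $\eta\downarrow0$. By the classical maximum
principle $v^{(\eta)}\ge2^nU_n-o(1)$ in $B_R$. Thus $v\ge2^nR^2/4$ in
$B_{R/2}$ (a.e.) for every $n$, which is impossible. The theorem is proved.

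\section{Appendix}

Here we prove Theorem \ref{thm J} and find the asymptotics of $p_*$.

Let $\sigma_j(\lambda)$ be the elementary symmetric functions of
$\lambda\in\bR^n$, and let $\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}$.
Entries are numbered so that $\lambda_1\ge\dots\ge\lambda_n$, and
$\lambda|i$ is $\lambda$ with the $i$th entry deleted. Symmetric functions and
sets are carried over to $\cS$ by means of eigenvalues. We use the following
standard properties (see \cite{CNS}). The cone $\Gamma_k$ is convex, both in
$\bR^n$ and in $\cS$, and $\sigma_k=0$ on its boundary. Increasing an entry
preserves $\Gamma_k$, and deleting one maps $\Gamma_k$ into $\Gamma_{k-1}$.
In particular, $\lambda_k>0$ in $\Gamma_k$, and
$\lambda_k+\dots+\lambda_n\ge0$ in $\bar\Gamma_k$. It follows that in
$\bar\Gamma_k$
\begin{equation}\label{small}
|\lambda_j|\le n\lambda_k,\qquad
|\sigma_j(\lambda)|\le N(n)|\lambda|^{k-1}\lambda_k^{j-k+1}\qquad(j\ge k).
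\end{equation}

For a noninteger real $q$ and $t>0$ put
$$
\Psi_q(\lambda,t)=(-1)^{\lfloor q\rfloor}\sum_{j=0}^n
\frac{(-1)^j\sigma_j(\lambda)\,t^{q-j}}{q-j}.
$$
This function is symmetric in $\lambda$, affine in each $\lambda_i$, and
homogeneous of degree $q$ in $(\lambda,t)$. With
$\partial_i=\partial/\partial\lambda_i$ we have
\begin{equation}\label{der}
\partial_i\Psi_q(\lambda,t)=\Psi_{q-1}(\lambda|i,t),\qquad
\partial_t\Psi_q(\lambda,t)=(-1)^{\lfloor q\rfloor}t^{q-1}
\prod_i(1-\lambda_i/t).
\end{equation}

Now let $1<q<n$ and $k=\lfloor q\rfloor$. Following \cite{CTW}, define on
$\bar\Gamma_k$
$$
Q(\lambda)=\Psi_q(\lambda,\lambda_k)\ \text{ if }\lambda_k>0,\qquad
Q(\lambda)=0\ \text{ if }\lambda_k=0 .
$$
By \eqref{small}, $Q$ is continuous and $|Q|\le N|\lambda|^q$. The $k$th
largest entry is a Lipschitz function of $\lambda$, and $\partial_t\Psi_q=0$
at $t=\lambda_k$. Hence $Q\in C^1(\Gamma_k)$ and
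$\partial_iQ(\lambda)=\Psi_{q-1}(\lambda|i,\lambda_k)$.

We say that $t>0$ is {\em $k$-adapted\/} to $\lambda$ if at least $k-1$
entries of $\lambda$ are $\ge t$ and at most $k$ are $>t$. Assertion (i) of
the next lemma and its proof come from \cite[Section 4]{CTW}.

\begin{lemma}\label{lem alg}
Let $q\in(1,n)$ be a noninteger and $k=\lfloor q\rfloor$.

(i) If $\lambda\in\partial\Gamma_k$ and $t$ is $k$-adapted to $\lambda$, then
$\Psi_q(\lambda,t)\le0$. In particular, $Q\le0$ on $\partial\Gamma_k$.

(ii) If $\lambda\in\Gamma_k$, $t$ is $k$-adapted to $\lambda$, and
$\Psi_q(\lambda,t)>0$, then $\partial_j\Psi_q(\lambda,t)>0$ for all $j\ge k$.

(iii) If $\lambda\in\Gamma_k$, $Q(\lambda)>0$, $j\ge k$, and
$\lambda_i>\lambda_j$, then $\partial_jQ(\lambda)>\partial_iQ(\lambda)$.
\end{lemma}

Proof. (i) By \eqref{der}, on the interval of $k$-adapted $t$ the function
$\Psi_q(\lambda,t)$ increases for $t<\lambda_k$ and decreases for
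$t>\lambda_k$. If $\lambda_k=0$, then $\sigma_j=0$ for $j\ge k$, so that
$\Psi_q(\lambda,0+)=0$ and we are done. Otherwise it suffices to consider
$t=\lambda_k=1$. Put
$$
T_k(\lambda,s)=(-1)^{k-1}\sum_{j<k}(-s)^j\sigma_j(\lambda),\qquad
E_k(\lambda,s)=(-1)^k\sum_{j\ge k}(-s)^j\sigma_j(\lambda).
$$
Since $\sigma_k(\lambda)=0$, termwise integration gives
$$
\Psi_q(\lambda,1)=-\int_1^\infty T_k(\lambda,s)s^{-q-1}\,ds
-\int_0^1E_k(\lambda,s)s^{-q-1}\,ds .
$$
Thus it is enough to show that, for any $\lambda\in\bar\Gamma_k$ with
$\lambda_k=1$, we have $T_k\ge0$ for $s\ge1$ and $E_k\ge0$ for $s\in[0,1]$.

For $0\le s<1/\lambda_1$ the vector $\xi$ with entries
$\lambda_i/(1-s\lambda_i)\ge\lambda_i$ is in $\bar\Gamma_k$. Therefore
$\partial_s^kE_k=k!\,\sigma_k(\xi)\prod_i(1-s\lambda_i)\ge0$, and $E_k\ge0$ on
$[0,1/\lambda_1]$ by Taylor's formula. As $T_1=1$, this settles the case
$k=1$. For $k\ge2$ both $X=T$ and $X=E$ satisfy
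$$
X_k(\lambda,s)=(\lambda_1s-1)X_{k-1}(\lambda|1,s)
+s^{k-1}\sigma_{k-1}(\lambda|1).
$$
This gives the required signs for $s\ge1/\lambda_1$ by induction on $k$.

(ii) Decrease $\lambda_j$ until the vector reaches $\partial\Gamma_k$. The
first $k-1$ entries do not change, so $t$ remains $k$-adapted. By (i), at the
end $\Psi_q\le0$. Since $\Psi_q$ is affine in this entry, its slope is
positive.

(iii) Put $t=\lambda_k$ and let $\mu$ be $\lambda$ with the $i$th and $j$th
entries deleted. We have
\begin{equation}\label{schur}
\partial_jQ-\partial_iQ=(\lambda_i-\lambda_j)\Psi_{q-2}(\mu,t).
\end{equation}
If $k=1$, then by \eqref{der} the function $\Psi_{q-2}(\mu,\cdot)$ strictly
decreases on $[\lambda_1,\infty)$, and it tends to zero at infinity. Hence it
is positive at $t$.

Let $k\ge2$. By (ii), $\partial_jQ>0$, so we may assume that
$\partial_iQ=\Psi_{q-1}(\lambda|i,t)>0$. The vector $\lambda|i$ is in
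$\Gamma_{k-1}$, the number $t$ is $(k-1)$-adapted to it, and $\lambda_j$
occupies in it the position $j-1\ge k-1$. Assertion (ii) with $q-1$ in place
of $q$ gives $\Psi_{q-2}(\mu,t)>0$, and we use \eqref{schur}. The lemma is
proved.

From now on $n=d$.

\begin{lemma}\label{lem mat}
Let $q\in(p_*,d)$ be a noninteger and $k=\lfloor q\rfloor$. Then
$Q\le N(d,\delta,q)(P^-)_+^q$ on $\bar\Gamma_k$.
\end{lemma}

Proof. We first show that
\begin{equation}\label{incl}
Q(\lambda)>0\quad\Longrightarrow\quad
\sum_i(\lambda_i)_-<\delta^2\sum_i(\lambda_i)_+ .
\end{equation}
Suppose that this fails for some $\lambda$. By Lemma \ref{lem alg} (i),
$\lambda\in\Gamma_k$. Hence the number $m$ of its negative entries satisfies
$1\le m\le d-k$. By homogeneity we may assume that $\sum_i(\lambda_i)_+=d-m$.

Let $X$ be the set of $\xi\in\bar\Gamma_k$ whose first $d-m$ entries are
nonnegative with sum $d-m$, and whose last $m$ entries are nonpositive with
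sum at most $-\delta^2(d-m)$. This set contains $\lambda$, and it is compact
because $\sigma_1\ge0$ on it. Let $\xi$ maximize $Q$ over $X$, with entries in
decreasing order. Then $Q(\xi)>0$, so $\xi$ lies in the open set $\Gamma_k$.

If the entries in one of the two groups were not all equal, we could move a
small amount from the largest entry of that group to the smallest. Since
$d-m\ge k$, this would increase $Q$ by Lemma \ref{lem alg} (iii). If the sum
of the second group were less than $-\delta^2(d-m)$, we could increase $Q$ by
raising $\xi_d$, by Lemma \ref{lem alg} (ii). Hence $\xi$ is the diagonal of
the matrix $M_m=M_m(y_m)$ from Section \ref{sec non}.

Put $v_j=\Psi_q(M_j(y_m),1)$. We know that $v_m>0$, and repeated use of Lemma
\ref{lem alg} (ii) gives $v_0>\dots>v_m>0$. At the point $(M_j,1)$, $j<d$, we
have $\partial_t\Psi_q=0$. The derivative of $\Psi_q$ in an entry equal to $1$
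is $(v_j-v_{j+1})/(1+y_m)$, and in an entry equal to $-y_m$ it is
$(v_{j-1}-v_j)/(1+y_m)$. Thus Euler's identity for $\Psi_q$ says that the
$v_j$ satisfy \eqref{rec}, and so $v_j=v_0\Pi_j(q,y_m)$. By \eqref{sturm} we
get $q<\kappa_m(y_m)\le p_*$. This contradiction proves \eqref{incl}.

Since $p_*$ is continuous in $\delta$, \eqref{incl} also holds with some
$\delta'<\delta$ in place of $\delta$. Hence, wherever $Q>0$,
$$
P^-(\lambda)=\delta\sum_i(\lambda_i)_+-\delta^{-1}\sum_i(\lambda_i)_-
\ge N^{-1}|\lambda| .
$$
It only remains to recall that $Q\le N|\lambda|^q$. The lemma is proved.

The following is a periodic version of \cite[Proposition 3.2]{CTW}.

\begin{lemma}\label{lem morse}
Let $q\in(1,d)$ be a noninteger and $k=\lfloor q\rfloor$. If
$z\in C^{1,1}(\bT^d)$ and $I+D^2z\in\bar\Gamma_k$ (a.e.), then
$$
\int_{\bT^d}Q(I+D^2z)\,dx\ge Q(I)>0 .
$$
\end{lemma}

Proof. Partial fractions give $Q(I)=d!/\prod_{j=0}^d|q-j|>0$. For $t>0$
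introduce the following continuous function on $\cS$:
$$
\ell_t(M)=(-1)^{k-1}\Big(\det(tI-M)I_{t>\lambda_k(M)}
-\sum_{j=0}^k(-1)^j\sigma_j(M)t^{d-j}\Big).
$$
We claim that for $t\ne1$
\begin{equation}\label{ell}
\int_{\bT^d}\ell_t(I+D^2z)\,dx\ge\ell_t(I).
\end{equation}
By mollification we may assume that $z$ is smooth. The mean of
$\sigma_j(I+D^2z)$ is $\sigma_j(I)$, since minors are null Lagrangians. So
only the term with the determinant needs attention.

By Sard's theorem, for almost every $y$ the function
$(t-1)|x|^2/2-z(x)-y\cdot x$ has finitely many critical points in $\bR^d$, all
nondegenerate. Let $c_i(y)$ be the number of those of index $i$. If $t>1$,
this function tends to $+\infty$ at infinity, and the Morse inequalities say
that
$$
\sum_ic_is^i=1+(1+s)R(s),
$$
where $R$ is a polynomial with nonnegative coefficients. If $t<1$, we apply
this to the negative of the function and get the same relation with $s^d$ in
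place of $1$. Since $k-1<d$, in both cases
$$
(-1)^{k-1}\Big(\sum_{i<k}(-1)^ic_i(y)-I_{t>1}\Big)\ge0 .
$$

Integrate this over $y\in(t-1)[0,1)^d$ and use the area formula for the
mapping $x\mapsto(t-1)x-Dz(x)$ of $\bT^d$ to $\bR^d/(t-1)\mathbb Z^d$. Its
Jacobian matrix is $tI-M$ with $M=I+D^2z$. When nonsingular, this matrix has
index less than $k$ exactly if $t>\lambda_k(M)$. We obtain
$$
(-1)^{k-1}\Big(\int_{\bT^d}\det(tI-M)I_{t>\lambda_k(M)}\,dx-(t-1)_+^d\Big)\ge0,
$$
which proves \eqref{ell}.

For $M\in\bar\Gamma_k$, termwise integration over $t<\lambda_k$ and over
$t>\lambda_k$ gives
$$
\int_0^\infty t^{q-d-1}\ell_t(M)\,dt=Q(M).
$$
By \eqref{small} the integral of the absolute value is at most $N|M|^q$.
Now \eqref{ell} and Fubini's theorem prove the lemma.

{\bf Proof of Theorem \ref{thm J}.} By H\"older's inequality we may assume
that $q\in(p_*,d)$ is a noninteger. Put $k=\lfloor q\rfloor$. Let
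$\mathcal A$ be the set of positive definite $a$ such that $\tr aM\ge0$ for
all $M\in\bar\Gamma_k$. It contains $I$, and it is dense in the cone dual to
$\bar\Gamma_k$. Call $w\in C(\bT^d)$ admissible if $\tr a(I+D^2w)\ge0$ in the
sense of distributions for all $a\in\mathcal A$. As with subharmonic
functions, this property is local and is preserved by maxima, convex
combinations, translations, and uniform limits.

Let $z$ be the supremum of all admissible $w\le\phi$. Translation shows that
$z$ is Lipschitz. By Dini's theorem it is a uniform limit of admissible
functions, and hence admissible. With $C=\sup|D^2\phi|$ the function
$$
\tfrac12\big(z(x+h)+z(x-h)\big)-C|h|^2
$$
is admissible and does not exceed $\phi$, so it does not exceed $z$. Thus $z$
is semiconcave. Since also $\Delta z\ge-d$, we have $z\in C^{1,1}(\bT^d)$, and
$I+D^2z\in\bar\Gamma_k$ (a.e.).

Almost everywhere on $\{z=\phi\}$ we have $D^2z=D^2\phi$. Almost everywhere on
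$\{z<\phi\}$ we have $I+D^2z\in\partial\Gamma_k$. Indeed, suppose that at a
point $x_0$ of this set $z$ has a second-order Taylor polynomial $T$ with
$I+D^2T\in\Gamma_k$. Take a small $\varepsilon>0$ and then a small $r>0$, and
replace $z$ in $B_r(x_0)$ with
$$
\max\big(z,\,T+\varepsilon(r^2/2-|x-x_0|^2)\big).
$$
The result is admissible, does not exceed $\phi$, and is larger than $z$ at
$x_0$, which is impossible.

Now Lemmas \ref{lem morse}, \ref{lem alg} (i), and \ref{lem mat} give
$$
0<Q(I)\le\int_{\{z=\phi\}}Q(I+D^2z)\,dx
\le N\int_{\bT^d}\big(P^-(I+D^2\phi)\big)_+^q\,dx .
$$
The theorem is proved.

\begin{lemma}\label{lem asym}
We have
$\big|p_*(d,\delta)-(1-\delta)^2(1+\delta)^{-2}d\big|\le N(\delta)\sqrt d$.
\end{lemma}

Proof. Fix $m$ and put $a_j=jy_m/(1+y_m)$, $b_j=(d-j)/(1+y_m)$. Then
$a_m=\delta^2b_m$ and $b_m\le b_0\le m\delta^{-2}$. Symmetrizing the
tridiagonal matrix in \eqref{rec}, we see that $\kappa_m(y_m)$ is the minimum
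of
$$
\sum_{j=0}^{m-1}\big(\sqrt{b_j}\,w_j-\sqrt{a_{j+1}}\,w_{j+1}\big)^2
$$
over unit vectors $(w_0,\dots,w_{m-1})$, with $w_m=0$. Since $b_j\ge b_m$ and
$a_{j+1}\le a_m$, the triangle inequality gives
$\kappa_m(y_m)\ge(1-\delta)^2b_m$.

Let $l=\lceil\sqrt d\,\rceil$. If $m\le l$, then
$\kappa_m(y_m)\le b_0\le l\delta^{-2}$. Otherwise take $w_j=l^{-1/2}$ for
$m-l\le j<m$ and $w_j=0$ for other $j$. The two extreme nonzero terms of the
sum are at most $d/l$ each. Each of the other $l-1$ terms is at most $l^{-1}$
times
$$
b_m+l+a_m-2\delta b_m(1-l/m)\le(1-\delta)^2b_m+3l/\delta .
$$
Thus $\kappa_m(y_m)\le(1-\delta)^2b_m+N\sqrt d$ for all $m$.

Finally, $b_m=m(d-m)/(m+\delta^2(d-m))$. As a function of real $m\in[0,d]$,
this is Lipschitz with a constant $N(\delta)$, and it attains its maximum
$d/(1+\delta)^2$ at $m=\delta d/(1+\delta)$. The lemma is proved.

\end{document}
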